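\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainA}{Main Result A}
\newtheorem*{mainB}{Main Result B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dHR}{\operatorname{d}_{\mathrm{HR}}}
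\newcommand{\drD}{\operatorname{d}_{\mathrm{rD}}}

\begin{document}

\title[Stability after ampliation]{Stability after ampliation, amenability, and the Halmos problem up to isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A55 (Primary) 47A13, 46L05, 43A07 (Secondary)}
\keywords{Almost commuting operators, ampliation, amenability, quantum expanders, Koszul complex}

\begin{abstract}
A system of operator relations is {\em stable after ampliation} if, for every sufficiently accurate approximate solution $T$, the tuple $T\otimes 1_{\ell^2}$ is close in norm to an exact solution.
Lin proved this for commuting unitaries, and Gerhold and Shalit for ergodic twisted commutation relations.
We show that the phenomenon characterizes amenability: finitely generated amenable groups are stable after ampliation, and a finitely generated group $G$ is amenable if and only if $(\bZ\wr G)\times\bZ$ is stable after ampliation.
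A system of relations prescribing which of $d$ unitaries commute is stable after ampliation if and only if its graph is a disjoint union of complete graphs.
Finally, Halmos's problem for arbitrary operators has a negative answer even up to $*$-isomorphism: there are almost commuting $4$-tuples of contractions, and $8$-tuples of contractive matrices, all of whose ampliations are uniformly far from the commuting tuples.
The obstruction is a spectrum, which exact solutions must carry unchanged along an arbitrarily long chain of quantum expanders.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

When an approximate solution of an operator equation is far from the exact solutions, the reason is usually that some integer, such as an index or a winding number, does not vanish.
Such integers are lost in infinite direct sums, and so one is led to ask:

\vskip 5pt
\begin{center}
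{\em Once an approximate solution is repeated infinitely many times,\\ can anything still keep it away from the exact solutions?}
\end{center}
\vskip 5pt

The model case is the problem of Rosenthal \cite{Ros} and Halmos \cite{Hal}, whether almost commuting contractions are close to commuting ones.
For two selfadjoint matrices they are, by Lin's theorem \cite{Lin97}.
Counterexamples were found by Berg and Olsen for two selfadjoint operators \cite{BO}, by Voiculescu for two unitary matrices \cite{Voi83}, by Davidson for three selfadjoint matrices \cite{Dav}, and by Choi for two arbitrary matrices \cite{Choi}.
All of these examples are topological in nature, and all of them can be corrected after passing from $T$ to $T\otimes 1_{\ell^2}$; see \cite{Lin98,Lin24}.

Gerhold and Shalit \cite{GS24} proposed to study stability in this form, which amounts to stability up to $*$-isomorphism.
They established it for the relations $U_\ell U_k=e^{i\theta_{k,\ell}}U_kU_\ell$ with $\Theta=(\theta_{k,\ell})$ ergodic, by nearly dilating an approximate solution to an exact one and then dilating back.
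Later, Lin \cite{Lin25} corrected approximate representations of amenable groups, and of nuclear C*-algebras satisfying the UCT, under a fullness hypothesis.
All these results concern approximate solutions of finitely many relations.
For maps that are almost multiplicative {\em uniformly} on a group the boundary is known: amenability is sufficient for stability by Kazhdan's theorem \cite{Kaz}, and it is necessary according to the recent preprint \cite{OAI}.

\subsection{Objective}

Our aim is to find out how far stability after ampliation extends.

\begin{definition}\label{def:stable}
Let $p_1,p_2,\ldots$ be $*$-polynomials in $d$ variables.
The unitary relations $p_j=0$ are {\em stable after ampliation} if for every $\eps>0$ there are $\delta>0$ and $n$ with the following property.
Whenever $U$ is a unitary $d$-tuple on $\cH$ with $\|p_j(U)\|\le\delta$ for $j\le n$, there is a unitary $d$-tuple $V$ on $\cH\otimes\ell^2$ with $p_j(V)=0$ for all $j$ and $\|U\otimes 1-V\|<\eps$.
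\end{definition}

A finitely generated group is stable after ampliation if its defining relations are.
This does not depend on the presentation.

\begin{mainA}[Corollary \ref{cor:raag} and Theorem \ref{thm:amenable} below]
Every finitely generated amenable group is stable after ampliation, and a finitely generated group $G$ is amenable if and only if $(\bZ\wr G)\times\bZ$ is stable after ampliation.
For a finite graph $\Gamma$, the relations
\[
U_iU_j=U_jU_i\qquad(\{i,j\}\text{ an edge of }\Gamma)
\]
are stable after ampliation if and only if every connected component of $\Gamma$ is complete.
\end{mainA}

In particular $F_2\times\bZ$, where $F_2$ is the free group, is not stable after ampliation.
Our example has vanishing winding numbers, so it also settles, in the negative, the free-by-cyclic case of a question of Willett \cite[\S1.4]{Wil}; see Remark \ref{rem:willett}.

One might still expect a positive answer when {\em all} the variables are required to commute.
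This fails once the operators are not assumed to be normal.

\begin{mainB}[Theorems \ref{thm:four} and \ref{thm:eight} below]
There is $\eps>0$ such that for every $\delta>0$ there are contractions $T_1,\ldots,T_4$ on a Hilbert space $\cH$ with $\|T_iT_j-T_jT_i\|<\delta$ for all $i,j$, and yet
\[
\|T\otimes 1_\cK-R\|\ge\eps
\]
for every Hilbert space $\cK\ne0$ and every commuting tuple $R$ on $\cH\otimes\cK$.
With eight contractions instead of four, $\cH$ can be taken finite dimensional.
\end{mainB}

We do not know what happens for two or three arbitrary operators.

The positive part of Main Result A is proved in Section \ref{sec:nuclear}.
It is a short combination of known tools, close to \cite{Lin25} and to the work of Kirchberg and Phillips on continuous fields \cite{KP}.
The substance of the paper lies in the negative results, which all rest on Proposition \ref{prop:chain}.
The use of property (T) to manufacture isolated spectral projections is familiar from \cite{Voi90,HLS}, and Ioana \cite{Ioa21} used quantum expanders to show that $F_2\times F_2$ is unstable in the Hilbert--Schmidt norm.
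What we add is to line up many such projections in a chain along which an almost commuting operator drifts, whereas an exactly commuting operator cannot drift at all.

\subsection{Distances and conventions}

Hilbert spaces are nonzero and separable, and the norm of a tuple is the maximum of the norms of its entries.
If some ampliation of $T$ is within $\eps$ of an exact solution then so is $T\otimes1_{\ell^2}$.
Thus it suffices to treat the infinite ampliation, which we denote by $T\otimes 1$.

For unitary $d$-tuples $u,v$, the Haagerup--R{\o}rdam distance $\dHR(u,v)$ is the infimum of $\|\pi(u)-\rho(v)\|$ over faithful representations $\pi,\rho$ of $C^*(u),C^*(v)$ on a common space.
By Voiculescu's theorem it equals the distance between the unitary orbits of $u\otimes1$ and $v\otimes 1$.
Let $\drD(u\to v)$ be the infimum of $\|u-\Psi(v)\|$ over unital completely positive (UCP) maps $\Psi$.
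We shall use the inequality of Gerhold and Shalit \cite[Theorem 2.1]{GS24},
\begin{equation}\label{eq:GS}
\dHR(u,v)\le 10\max\{\drD(u\to v),\drD(v\to u)\}^{1/2}.
\end{equation}
Tuples $T^{(n)}$ {\em converge strongly} to $T$ if $\|p(T^{(n)})\|\to\|p(T)\|$ for every $*$-polynomial $p$.
In that case the matrix ranges converge at every level \cite[Theorems 2.3 and 2.4]{GS21}.
In particular, for every UCP map $\alpha\colon C^*(T)\to M_k$ there are UCP maps $\alpha_n\colon C^*(T^{(n)})\to M_k$ with $\alpha_n(T^{(n)})\to\alpha(T)$.

\section{Nuclear relations are stable after ampliation}\label{sec:nuclear}

\begin{proposition}\label{prop:strong}
If the unitary tuples $U^{(n)}$ converge strongly to $W$, and $C^*(W)$ is nuclear, then $\dHR(U^{(n)},W)\to0$.
\end{proposition}

\begin{proof}
The assignment $W\mapsto(U^{(n)})_n$ embeds $C^*(W)$ into $\prod B(\cH_n)/\bigoplus B(\cH_n)$.
By the Choi--Effros theorem \cite{CE} the embedding has a UCP lift, and so $\drD(U^{(n)}\to W)\to0$.

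Given $\eps>0$, nuclearity provides UCP maps $\alpha\colon C^*(W)\to M_k$ and $\beta\colon M_k\to C^*(W)$ with $\|\beta\alpha(W)-W\|<\eps$.
With $\alpha_n$ as above, $\|\beta\alpha_n(U^{(n)})-W\|<\eps$ for large $n$.
Hence $\drD(W\to U^{(n)})\to0$ as well, and \eqref{eq:GS} applies.
\end{proof}

\begin{theorem}\label{thm:nuclear}
If every unitary solution of the relations $p_j=0$ generates a nuclear C*-algebra, then the relations are stable after ampliation.
In particular, finitely generated amenable groups are stable after ampliation.
\end{theorem}

\begin{proof}
Otherwise there are $\eps>0$ and unitary tuples $U^{(n)}$ such that $\|p_j(U^{(n)})\|\to0$ for every $j$, while each $U^{(n)}\otimes1$ is at distance at least $\eps$ from the solutions.
After passing to a subsequence, $\|p(U^{(n)})\|$ converges for every $*$-polynomial $p$.
Then $U^{(n)}$ converges strongly to its class $W$ in $\prod B(\cH_n)/\bigoplus B(\cH_n)$.
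Since $W$ is a solution, this contradicts Proposition \ref{prop:strong}.
\end{proof}

\begin{remark}\label{rem:log}
If $x$ is a selfadjoint contraction, then $\|e^{ix}-1\|<0.96$.
The power series of the logarithm therefore shows that if $u$ is close to $e^{ix}$, then $-i\log u$ is close to $x$, uniformly in $x$, and commutes with everything that commutes with $u$.
In particular, by exponentiating real and imaginary parts, Proposition \ref{prop:strong} extends to contractions: if $T^{(n)}\to T$ strongly and $C^*(T)$ is nuclear, then suitable unitary conjugates of $T^{(n)}\otimes1$ converge in norm to $T\otimes1$.
\end{remark}

\section{Obstructing approximation with a chain of expanders}\label{sec:chain}

From now on $N$ is a large integer.
Constants, including those implicit in $O(\cdot)$, never depend on $N$.

\subsection{The basic chain construction}

Let $g_1,\ldots,g_6$ be the elementary generators of $SL_3(\bZ)$.
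By property (T) \cite{BHV} there is $\kappa\in(0,1)$ such that, for every unitary representation $\sigma$, the operator
\[
12-\sum_{i=1}^6\bigl(\sigma(g_i)+\sigma(g_i)^*\bigr)
\]
has spectrum in $\{0\}\cup[\kappa,24]$.
Its kernel is the space of invariant vectors.
We also need the following standard fact.

\begin{lemma}
There are $2N$ pairwise inequivalent irreducible unitary representations $\sigma_x$, $x\in\bZ/2N\bZ$, of $SL_3(\bZ)$ on a common space $\bC^m$.
\end{lemma}

\begin{proof}
Take a prime $p\ge2N+2$ and let $V=\bF_p^3\setminus\{0\}$.
The group has $p$ orbits on $V\times V$, namely $p-1$ orbits of proportional pairs and one of independent pairs.
So its commutant on $\ell^2(V)$ has dimension $p$.
The characters of the scalar action of $\bF_p^\times$ split $\ell^2(V)$ into $p-1$ invariant subspaces of dimension $p^2+p+1$, and the one that contains the constants splits once more.
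The resulting $p$ projections span the commutant, so the summands are irreducible and inequivalent.
Use those belonging to nontrivial characters.
\end{proof}

Let $H=\ell^2(\bZ/2N\bZ)\otimes\bC^m$, let $e_x$ be the projection onto $\delta_x\otimes\bC^m$, and let $|x|\in\{0,\ldots,N\}$ be the distance from $x$ to $0$ in the cycle.
Put $X_i=\bigoplus_x\sigma_x(g_i)$ for $i\le6$, let $X_7$ be the shift $\delta_x\otimes\xi\mapsto\delta_{x+1}\otimes\xi$, and put $X_{7+i}=X_i^*$ for $i\le 7$.
Thus $X$ is a $14$-tuple of unitary matrices.
The matrix $h=\sum_x\frac{|x|}{N}e_x$ satisfies
\begin{equation}\label{eq:h}
0\le h\le1,\qquad he_0=0,\qquad he_N=e_N,\qquad\|hX_i-X_ih\|\le1/N .
\end{equation}
We keep this notation throughout.
Note that nothing is assumed about the adjoints of $Y$, $Y'$ and $a$ in the next proposition.

\begin{proposition}\label{prop:chain}
There is $\eps_0>0$, independent of $N$, with the following property.
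Let $\theta\colon B(H)\to B(\cL)$ be a nonzero $*$-homomorphism, not necessarily unital.
Let $Y,Y'\in B(\cL)^{14}$ be within $\eps_0$ of $\theta(X)$, and let $a\in B(\cL)$ satisfy
\[
\|a\|\le2,\qquad\|(a-1)\theta(e_N)\|\le\eps_0,\qquad aY_i=Y_i'a\quad(i=1,\ldots,14).
\]
\begin{enumerate}
\item If $Y=Y'$, then $\|a\theta(e_0)\|>\eps_0$.
\item There are no $c,c'\in B(\cL)$ with $\|c\|\le\eps_0$, $\|c'-\theta(e_0)\|\le\eps_0$ and $ac=c'a$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on $\cL\otimes\bC^m$, and identify $b\in B(\cL)$ with $b\otimes1$.
For every $x$ put
\[
L_x(Y)=12-\sum_{i=1}^6\Bigl(Y_i\otimes\ol{\sigma_x(g_i)}+Y_{7+i}\otimes\ol{\sigma_x(g_i)}^{\,*}\Bigr).
\]
By Schur's lemma, the invariant vectors of $(\bigoplus_y\sigma_y)\otimes\ol{\sigma_x}$ are the multiples of $\delta_x\otimes\sum_j\xi_j\otimes\xi_j$, where $(\xi_j)$ is the standard basis of $\bC^m$.
Let $p_x$ be the image under $\theta\otimes\mathrm{id}$ of the projection onto this line.
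Then $L_x(\theta(X))$ is selfadjoint, its spectrum lies in $\{0\}\cup[\kappa,24]$, and $p_x$ is the projection onto its kernel.
Moreover,
\[
0\ne p_x\le\theta(e_x),\qquad\theta(X_7)p_x\theta(X_{14})=p_{x+1}.
\]

Let $P_x$ be the Riesz idempotent of $L_x(Y)$ for the circle $|z|=\kappa/2$.
It is defined when $\eps_0$ is small, and $P_x=p_x+O(\eps_0)$ uniformly in $x$.
In particular $P_x\ne0$.
Put
\[
W_x=P_{x+1}Y_7P_x,\qquad\widetilde W_x=P_xY_{14}P_{x+1}.
\]
Then $\widetilde W_xW_x=P_x+O(\eps_0)$ and $W_x\widetilde W_x=P_{x+1}+O(\eps_0)$.
So each $W_x\colon\ran P_x\to\ran P_{x+1}$ is invertible, and therefore so is
\[
W=W_{N-1}\cdots W_0\colon\ran P_0\to\ran P_N .
\]
We need no bound on $W$ or $W^{-1}$, and this is why the length of the chain does not matter.

Define $P_x'$ and $W'$ in the same way from $Y'$.
As $aL_x(Y)=L_x(Y')a$, we have $aP_x=P_x'a$.
Hence $a$ restricts to maps $a_x\colon\ran P_x\to\ran P_x'$, and
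\begin{equation}\label{eq:transport}
a_NW=W'a_0 .
\end{equation}

(1) If $Y=Y'$, then $a_0$ and $a_N$ are similar by \eqref{eq:transport}, so they have the same nonempty spectrum.
But $\|a_N-1\|=O(\eps_0)$, whereas $\|a\theta(e_0)\|\le\eps_0$ would give $\|a_0\|=O(\eps_0)$.
This is impossible for small $\eps_0$.

(2) Both $aP_N$ and $P_NP_N'$ equal $p_N+O(\eps_0)$, so $a_N$ is invertible by the argument used for $W_x$.
By \eqref{eq:transport}, $a_0$ is invertible.
If $ac=c'a$, then $a_0$ is a similarity between $P_0cP_0$ on $\ran P_0$ and $P_0'c'P_0'$ on $\ran P_0'$.
The first of these is $O(\eps_0)$ and the second is $1+O(\eps_0)$, which is again impossible.
\end{proof}

\subsection{Partial commutation relations}

\begin{theorem}\label{thm:F2Z}
There is $\eps>0$ such that for every $N$ there are a matrix $0\le\tilde h\le1$ and unitary matrices $V_1,V_2$, with $\|\tilde hV_i-V_i\tilde h\|\le1/N$, for which no triple of operators $(A,B_1,B_2)$ within $\eps$ of $(\tilde h,V_1,V_2)\otimes1$ satisfies $AB_1=B_1A$ and $AB_2=B_2A$.
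\end{theorem}

\begin{proof}
Let $X_0=1$ and $\omega=e^{2\pi i/15}$, and let $E_{jl}$, $0\le j,l\le14$, be matrix units.
On $\bC^{15}\otimes H$ put
\[
\tilde h=1\otimes h,\qquad V_1=\sum_j\omega^jE_{jj}\otimes1,\qquad V_2=\frac1{\sqrt{15}}\sum_{j,l}\omega^{jl}E_{jl}\otimes X_j .
\]
Since $V_2$ is the product of $\bigoplus_jX_j$ and a Fourier matrix, it is unitary, and the commutator bound follows from \eqref{eq:h}.
There are fixed polynomials $q_j$ with $q_j(V_1)=E_{jj}\otimes1$, and
\[
15\,q_0(V_1)V_2q_j(V_1)V_2q_0(V_1)=E_{00}\otimes X_j .
\]
Let $Y_j$ be the same polynomial evaluated at $(B_1,B_2)$, and let $\theta(x)=E_{00}\otimes x\otimes1$.
Then $Y=\theta(X)+O(\eps)$.
If $\eps$ is small, $A$ cannot commute with $Y$, by \eqref{eq:h} and Proposition \ref{prop:chain}(1).
\end{proof}

\begin{corollary}\label{cor:raag}
The commutation relations given by a finite graph are stable after ampliation if and only if every component of the graph is complete.
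\end{corollary}

\begin{proof}
If every component is complete, apply Theorem \ref{thm:nuclear} to each component separately.
Otherwise some vertex has two nonadjacent neighbours.
Assign $e^{i\tilde h}$ to this vertex, $V_1$ and $V_2$ to the two neighbours, and $1$ to all other vertices.
The relations hold up to $1/N$, and Theorem \ref{thm:F2Z} and Remark \ref{rem:log} exclude nearby solutions.
\end{proof}

\begin{remark}\label{rem:willett}
The path $(e^{it\tilde h},V_1,V_2)$, $0\le t\le1$, joins our example to a representation of $F_2\times\bZ$ through $1/N$-approximate representations, so its winding number invariants vanish.
Willett \cite[\S1.4]{Wil} proved that such approximate representations of free-by-cyclic groups can be corrected after adding a suitable representation, and asked whether the added summand can be dispensed with.
We see that it cannot.

Note also that $C^*(F_2\times\bZ)$ has the lifting property (see \cite{FW}), in contrast with $C^*(F_2\times F_2)$ \cite{Ioa26,Roy}.
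Hence our tuples do nearly dilate to exact solutions.
It is the reverse dilation of \cite{GS24} that does not exist.
\end{remark}

\subsection{A characterization of amenability}

A nonamenable group need not contain a free subgroup, so we shall map a free group into it at random and use lamps to mark the image.
The idea comes from the theorem of Gaboriau and Lyons \cite{GL} and from its application to wreath products by Monod and Ozawa \cite{MO}.
For our purpose a tree-indexed random walk is enough.

\begin{theorem}\label{thm:amenable}
A finitely generated group $G$ is amenable if and only if $(\bZ\wr G)\times\bZ$ is stable after ampliation.
\end{theorem}

\begin{proof}
If $G$ is amenable then so is $(\bZ\wr G)\times\bZ$, and Theorem \ref{thm:nuclear} applies.
Suppose that $G$ is not amenable, and let $\Sigma$ be a finite symmetric generating set.
The group $\bZ\wr G$ is generated by $\Sigma$ and one lamp $t$, subject to the relations of $G$ and to $[t,gtg^{-1}]=1$ for $g\in G$.

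\smallskip
{\em Step 1: a random tree.}
Let $F$ be the free group on $c_1,\ldots,c_{16}$.
By Kesten's criterion, a high convolution power $\nu$ of the uniform measure on $\Sigma$ has norm at most $10^{-4}$ on $\ell^2(G)$.
Thus $\nu^{*j}(g)\le10^{-4j}$ for all $g$.
Let $D$ be the finite support of $\nu$.
Give $\Omega=(D^{16})^F$ the product measure and the Bernoulli action $(w\omega)(v)=\omega(vw)$.
Define $\gamma\colon F\times\Omega\to G$ by
\[
\gamma(c_i,\omega)=\omega(e)_i,\qquad\gamma(vw,\omega)=\gamma(v,w\omega)\gamma(w,\omega).
\]
A reduced word crosses distinct edges of the Cayley tree, so $\gamma(w,\cdot)$ has law $\nu^{*|w|}$.
For each $g$, the expected number of $w\ne e$ with $\gamma(w,\omega)=g$ is therefore at most $\sum_{j\ge1}32^j10^{-4j}<0.01$.
Consequently
\[
\Omega_0=\{\omega:\gamma(w,\omega)\ne e\text{ for all }w\ne e\}
\]
has measure at least $0.99$.
After discarding an invariant null set, $F$ acts freely and each map $\gamma(\cdot,\omega)$ is finite-to-one.

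The measure preserving action $w(\omega,g)=(w\omega,\gamma(w,\omega)g)$ of $F$ on $\Omega\times G$ commutes with right translation by $G$.
Each orbit meets each slice $\Omega\times\{g\}$ in a finite set.
Enumerate $G$ starting with $e$, fix a Borel linear order on $\Omega$, and select from each orbit the least point of the first slice that it meets.
This gives a Borel fundamental domain $Z$ containing $\Omega_0\times\{e\}$, which we identify with $\Omega_0$.
For $z\in Z$ and $g\in G$, write $zg=\beta(z,g)(z\cdot g)$ with $\beta(z,g)\in F$ and $z\cdot g\in Z$.
Then $z\mapsto z\cdot g$ is a measure preserving right action, and $\beta(z,gg')=\beta(z,g)\beta(z\cdot g,g')$.

\smallskip
{\em Step 2: a representation of $\bZ\wr G$.}
Represent $F$ on $H$ by $\sigma(c_i)=X_i$ for $i\le14$ and $\sigma(c_{15})=\sigma(c_{16})=1$.
Represent $G$ on $L^2(Z)\otimes H$ by
\[
(\pi(g)\xi)(z)=\sigma(\beta(z,g))\,\xi(z\cdot g).
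\]
For $i\le16$ and $g\in D$ let $\Omega_{i,g}=\{\omega\in\Omega_0\cap c_i\Omega_0:\gamma(c_i,c_i^{-1}\omega)=g\}$.
Choose a finitely valued function $Z\to\bT$ such that each $\Omega_{i,g}$ is a union of its level sets, and let $\pi(t)$ be multiplication by this function.
This extends $\pi$ to $\bZ\wr G$, and each $1_{\Omega_{i,g}}$ is a fixed polynomial in $\pi(t)$.

For $\omega\in\Omega_{i,g}$ we have $(\omega,g)=c_i(c_i^{-1}\omega,e)$, whence
\begin{equation}\label{eq:Ki}
\sum_{g\in D}1_{\Omega_{i,g}}\pi(g)=K_i\otimes\sigma(c_i).
\end{equation}
Here $K_i$ is the compression to $L^2(\Omega_0)$ of the Koopman operator of $c_i$ on $L^2(\Omega)$, extended by zero to $L^2(Z)$.

Put $M=\frac14\sum_{i=15}^{16}(K_i+K_i^*)$.
On the orthogonal complement of the constants the Koopman representation is a multiple of the regular representation, so there the uncompressed version of $M$ has norm $\sqrt3/2$.
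By the min-max principle, the spectral subspace of $M$ for $(\sqrt3/2,1]$ is at most one dimensional.
Since $\langle M1_{\Omega_0},1_{\Omega_0}\rangle\ge0.98$, it is spanned by a unit eigenvector $\zeta\in L^2(\Omega_0)$ with eigenvalue at least $0.98$.
The component $\zeta'$ of $\zeta$ orthogonal to the constants in $L^2(\Omega)$ satisfies $(1-\sqrt3/2)\|\zeta'\|^2\le0.02$.
Hence
\[
|\langle K_i\zeta,\zeta\rangle|\ge1-2\|\zeta'\|^2>0\qquad\text{for all }i.
\]
Let $p$ be the projection onto $\bC\zeta$, which is a continuous function of $M$.
Compress \eqref{eq:Ki} by $p\otimes1$ and divide by $\langle K_i\zeta,\zeta\rangle$.
We obtain elements $y_1,\ldots,y_{14}\in C^*(\bZ\wr G)$, {\em independent of $N$}, such that $\pi(y_i)=p\otimes X_i$.

\smallskip
{\em Step 3: an almost central unitary.}
Fix a positive integer $r$.
For large $L$, the set
\[
B=\{z\in\Omega_0:|\beta(z\cdot g,s)|\le L\text{ whenever }|g|\le r,\ s\in\Sigma\}
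\]
satisfies $\|\zeta-1_B\zeta\|<\eps_0/2$.
Let $\operatorname{dist}(z,B)=\inf\{|g|:z\in B\cdot g\}$, let $f(z)=\max\{0,1-\operatorname{dist}(z,B)/r\}$, and put $\hat h=f\otimes h$.
Then $\hat h$ commutes with $\pi(t)$.
For $s\in\Sigma$ we have $|f(z\cdot s)-f(z)|\le1/r$, and $|\beta(z,s)|\le L$ wherever $f(z)\ne0$.
So \eqref{eq:h} gives
\[
\|\pi(s)\hat h-\hat h\pi(s)\|\le\frac1r+\frac LN,\qquad\hat h(p\otimes e_0)=0,\qquad\|(\hat h-1)(p\otimes e_N)\|<\frac{\eps_0}2 .
\]
As $L$ does not depend on $N$, we may take first $r$ and then $N$ large.
Then $(\pi,e^{i\hat h})$ satisfies the relations of $(\bZ\wr G)\times\bZ$ as accurately as we please.

Suppose that a representation $(\pi',u)$ is within $\eps$ of $(\pi,e^{i\hat h})\otimes1$ on the generators.
Approximating the $y_i$ by elements of the group ring, we see that $Y_i=\pi'(y_i)$ is within $\eps_0$ of $p\otimes X_i\otimes1$ as soon as $\eps$ is below a threshold independent of $r$ and $N$.
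The operator $a=-i\log u$ commutes with $Y$, and for small $\eps$ it is within $\eps_0/2$ of $\hat h\otimes1$.
This contradicts Proposition \ref{prop:chain}(1) with $\theta(x)=p\otimes x\otimes1$.
\end{proof}

\section{Almost commuting tuples that stay far from commuting tuples}\label{sec:halmos}

Proposition \ref{prop:chain} needs a highly noncommutative tuple, while a commuting tuple generates a commutative algebra.
Our plan is to hide $X$ in the Koszul complex of an almost commuting tuple, in such a way that it can be read off from every nearby commuting tuple.

\subsection{The basic perturbation lemmas}

The first lemma is the classical encoding of operators by systems of subspaces (cf.\ \cite{Bre}).
For a $k$-tuple $Z$ of contractions on $\cL$, define maps $f^Z_j\colon\cL\to\cL\oplus\cL$, $1\le j\le k+3$, by
\[
f_1^Z=\binom10,\qquad f_2^Z=\binom01,\qquad f_3^Z=\binom11,\qquad f_{3+i}^Z=\binom1{Z_i}.
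\]

\begin{lemma}\label{lem:encode}
For small $\eps$ one can assign to every system $f$ within $\eps$ of some $f^Z$ a tuple $Y(f)=Z+O(\eps)$, so that for any two such systems $f,g$,
\[
bf_j=g_ja_j\ \text{ for all }j\quad\Longrightarrow\quad a_1Y_i(f)=Y_i(g)a_1\ \text{ for all }i.
\]
\end{lemma}

\begin{proof}
The operator $M=(f_1\ f_2)$ on $\cL\oplus\cL$ is $1+O(\eps)$.
For $j\ge3$ write $M^{-1}f_j=\binom{\alpha_j}{\beta_j}$ and $\gamma_j=\beta_j\alpha_j^{-1}$, and put $Y_i(f)=\gamma_3^{-1}\gamma_{3+i}$.
Mark the objects belonging to $g$ by a tilde.
The relations for $j=1,2$ say that $bM=\tilde M(a_1\oplus a_2)$.
The others then become $a_1\alpha_j=\tilde\alpha_ja_j$ and $a_2\beta_j=\tilde\beta_ja_j$.
Hence $a_2\gamma_j=\tilde\gamma_ja_1$ for all $j\ge3$, and the claim follows.
\end{proof}

The {\em Koszul complex} of commuting operators $\tau_1,\ldots,\tau_d$ on a Banach space $E$ is $E\otimes\Lambda^\bullet\bC^d$ with the differential $\partial=\sum_i\tau_i\otimes(\mathbf e_i\wedge\cdot)$.
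Suppose that the tuple is divided into subtuples, whose Koszul complexes have differentials $\partial_\nu$ and carry maps $s_\nu$ of degree $-1$.
Suppose also that the matrix entries of $\partial_\nu,s_\nu$ commute with those of $\partial_\mu,s_\mu$ for $\mu\ne\nu$.
Put $\Pi_\nu=1-\partial_\nu s_\nu-s_\nu\partial_\nu$.
On the graded tensor product, a telescoping sum gives the K\"unneth formula
\begin{equation}\label{eq:kunneth}
\partial s+s\partial=1-\prod_\nu\Pi_\nu,\qquad\text{where }s=\sum_\nu\Pi_1\cdots\Pi_{\nu-1}s_\nu .
\end{equation}

For commuting $d$-tuples $S$ on $\cH$ and $S'$ on $\cH'$, let $K(S,S')$ be the Koszul complex of the operators $\tau_i(Y)=S_i'Y-YS_i$ on $B(\cH,\cH')$.
We call the ordered pair $(S,S')$ {\em rigid} if there is a bounded map $s$ of degree $-1$ such that $\partial s+s\partial=1$ in degree one.
Rigidity passes to finite direct sums in each variable.
The next lemma is proved by the usual cohomological iteration, as in \cite{Kaz}.

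\begin{lemma}\label{lem:rigid}
If $(S,S')$ is rigid, there are $\eta,C>0$ with the following property.
If $R=\left(\begin{smallmatrix}A&B\\E&D\end{smallmatrix}\right)$ is a commuting tuple within $\eta$ of $S\oplus S'$, then $R$ leaves invariant the graph of an operator $Y\colon\cH\to\cH'$ with $\|Y\|\le C\|E\|$.
\end{lemma}

\begin{proof}
Suppose that $\|R-S\oplus S'\|\le\rho\le1$, and regard $E$ as an element of degree one in $K(S,S')$.
The lower left corner of $R_iR_j=R_jR_i$ gives $\|\partial E\|\le4\rho\|E\|$.
Let $Y=-sE$ and $L_Y=\left(\begin{smallmatrix}1&0\\Y&1\end{smallmatrix}\right)$.
The lower left corner of $L_Y^{-1}RL_Y$ is
\[
E+DY-YA-YBY=s\partial E+(D-S')Y-Y(A-S)-YBY,
\]
which has norm at most $(6\|s\|+\|s\|^2)\rho\|E\|$.
Fix $\rho$ so that this is at most $\|E\|/2$.
The conjugation moves $R$ by at most $C_1\|E\|$, for a constant $C_1$.
If $\eta(1+2C_1)\le\rho$, the step can be repeated indefinitely.
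Since $L_YL_{Y'}=L_{Y+Y'}$, the sum of the successive $Y$'s is as required.
\end{proof}

\begin{remark}\label{rem:split}
Suppose that $(S^{a},S^{b})$ is rigid for all $a\ne b$ in a finite index set.
Let $R$ be a commuting tuple which is sufficiently close to $\bigoplus_aS^{a}$, and whose off-diagonal blocks are $O(\eps)$.
Lemma \ref{lem:rigid} gives an invariant graph over each summand.
The operator that maps each summand onto its graph is $1+O(\eps)$, and it conjugates $R$ to a block diagonal tuple.
\end{remark}

Now let $\partial$ be the differential of a complex of Hilbert spaces, and assume that it has closed range.
Let $P$ be the projection onto the {\em harmonic space} $\ker(\partial\partial^*+\partial^*\partial)$, and let $\Gamma=\partial^*(\partial\partial^*+\partial^*\partial+P)^{-1}$.
Then
\[
\partial\Gamma+\Gamma\partial=1-P,\qquad\partial P=P\partial=\Gamma P=0 .
\]
We need two instances of the homological perturbation lemma (see \cite{Cra}).

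\begin{lemma}\label{lem:hpl}
Let $\partial'=\partial+t$ be another differential of degree one, with $2\|t\|\|\Gamma\|<1$.
\begin{enumerate}
\item The operator $Pt(1+\Gamma t)^{-1}P$ has square zero.
\item If the top degree is $d$ and $P=0$ in degree $d-1$, then in degree $d$ the operator $\Phi=P(1+t\Gamma)^{-1}$ is an idempotent with range $\ran P$ and kernel $\ran\partial'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $A=t(1+\Gamma t)^{-1}=(1+t\Gamma)^{-1}t$ we have
\[
(1+t\Gamma)(\partial A+A\partial+APA)(1+\Gamma t)=\partial t+t\partial+t(\Gamma\partial+\partial\Gamma+P)t=(\partial')^2=0 .
\]
So $\partial A+A\partial+APA=0$.
Now multiply by $P$ on both sides.

(2) Since $\Gamma P=0$, we have $\Phi P=P$.
In degree $d$ we have $\partial'\Gamma=1+t\Gamma-P$, and therefore $\Phi\partial'\Gamma=0$ and $1-\Phi=\partial'\Gamma(1+t\Gamma)^{-1}$.
Thus $\ker\Phi=\ran\partial'\Gamma$.
In degree $d-1$ the operator $\Xi=\partial'\Gamma+\Gamma\partial'=1+t\Gamma+\Gamma t$ is invertible, and $\partial'\Xi=\partial'\Gamma\partial'$.
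Hence $\ran\partial'\Gamma=\ran\partial'$ in degree $d$.
\end{proof}

In both constructions below, the Hilbert space is a direct sum of several {\em arms} and one {\em centre}.
We call an operator {\em admissible} if it maps the centre into the centre, and each arm into the sum of that arm and the centre.
The admissible operators form a norm closed unital algebra.

\subsection{Four operators}

\begin{theorem}\label{thm:four}
There are $\eps>0$ and, for every $N$, a $4$-tuple $T$ of contractions with commutators of norm $O(1/N)$, such that no commuting tuple is within $\eps$ of $T\otimes1$.
\end{theorem}

\begin{proof}
It suffices to construct tuples that are bounded uniformly in $N$.

\smallskip
{\em Step 1: building blocks.}
Let $V$ be the unilateral shift on $\ell^2$, with basis $\delta_0,\delta_1,\ldots$.
Put $V_t=|t|V$ for $t<0$ and $V_t=tV^*$ for $t>0$.
For $a\in(\mathbb R\setminus\{0\})^4$, let $S^a$ be the tuple on $(\ell^2)^{\otimes4}$ whose $i$th entry is $V_{a_i}$ acting on the $i$th factor.

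Suppose that $|t|\ne|t'|$, and consider the operator $Y\mapsto V_{t'}Y-YV_t$ (cf.\ \cite{DR}).
Of its two terms, the one with the larger coefficient has a one-sided inverse of norm $1/\max\{|t|,|t'|\}$.
Checking the four cases, this is a left inverse if $t>t'$ and a right inverse if $t<t'$.
A Neumann series gives an inverse of the whole operator on the same side, built from left and right multiplications by $V$ and $V^*$.

Let $|a_i|\ne|b_i|$ for all $i$, and use these inverses as the maps $s_i$ in \eqref{eq:kunneth}.
Then $\Pi_i$ is supported in degree one if $a_i>b_i$, and in degree zero otherwise.
So $\prod_i\Pi_i$ is supported in degree
\[
\ind(a,b)=\#\{i:a_i>b_i\}.
\]
We conclude that $(S^a\otimes1,S^b\otimes1)$ is rigid whenever $\ind(a,b)\ne1$.

We use the following points, where $j=1,\ldots,18$:
\begin{align*}
y_j&=(2j,\ 40-2j,\ 2j,\ 40-2j),& w&=(40,-40,80,80),\\
x_j&=(-40-j,\ 40+j,\ 2j+1,\ 41-2j),& z&=(-1,-1,90,90).
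\end{align*}
In each coordinate their absolute values are distinct.
The $j$th arm is $\{y_j,x_j\}$, and the centre is $\{w,z\}$.
By inspection,
\begin{equation}\label{eq:ind}
\begin{aligned}
\ind(a,b)&=2&&\text{if $a$ and $b$ lie in different arms},\\
\ind(a,b)&\ge2&&\text{if $a$ lies in the centre and $b$ in an arm}.
\end{aligned}
\end{equation}

\smallskip
{\em Step 2: the tuple.}
Let $H_a=H$ for $a$ in an arm, and $H_w=H_z=H\oplus H$.
Let $f=f^{(X,0)}$ and $g=f^{(X,e_0)}$ be the systems of $18$ maps associated with the $15$-tuples $(X,0)$ and $(X,e_0)$.
By \eqref{eq:h},
\begin{equation}\label{eq:square}
\|(h\oplus h)f_j-g_jh\|\le1/N .
\end{equation}
We draw arrows $a\to b$, each with a direction and a label $m_{ba}\colon H_a\to H_b$:
\[
\text{direction 1:}\quad y_j\xrightarrow{\ h\ }x_j,\quad w\xrightarrow{h\oplus h}z;\qquad\quad
\text{direction 2:}\quad y_j\xrightarrow{\ f_j\ }w,\quad x_j\xrightarrow{\ g_j\ }z .
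\]
Along an arrow of direction $i$, the $i$th coordinate passes from positive to negative, and the other coordinates increase without changing sign.

For $t<t'$ of the same sign, let $q<1$ be the ratio of the smaller absolute value to the larger.
The diagonal operator $D\delta_n=q^n\delta_n$ satisfies $DV_t=V_{t'}D$.
For an arrow $a\to b$ of direction $i$, let $\Delta_{ba}$ be the tensor product of the projection onto $\bC\delta_0$ in the $i$th factor with these diagonal operators in the other factors.
Then $\Delta_{ba}S^a_k=S^b_k\Delta_{ba}$ for $k\ne i$, and
\[
\Delta_{zw}\Delta_{wy_j}=\Delta_{zx_j}\Delta_{x_jy_j}.
\]
On $\bigoplus_a(\ell^2)^{\otimes4}\otimes H_a$ put $S=\bigoplus_aS^a\otimes1$ and
\[
T_i=S_i+c\sum_{a\to b\text{ of direction }i}\Delta_{ba}\otimes m_{ba}\qquad(i=1,\ldots,4).
\]
All commutators vanish except $[T_1,T_2]$, which is $O(1/N)$ by \eqref{eq:square}.
Up to unitary equivalence, the blocks of $S\otimes1$ do not depend on $N$.
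So we can fix $c>0$, independently of $N$, small enough for the applications of Lemmas \ref{lem:rigid} and \ref{lem:hpl} below.

\smallskip
{\em Step 3: nearby commuting tuples.}
Suppose that $R$ is commuting and $\|R-T\otimes1\|\le\eps$.
Since $T$ is admissible, \eqref{eq:ind} and Lemma \ref{lem:rigid} give a similarity $1+O(\eps)$ after which the centre is invariant for $R$.
The compression of $R$ to the sum of the arms is then a commuting tuple.
By \eqref{eq:ind} and Remark \ref{rem:split}, a second similarity $1+O(\eps)$ makes it block diagonal with respect to the arms.
Thus we may assume that $R$ is admissible and that $R=T\otimes1+O(\eps)$.

Let $\partial$, $\partial+\varphi$ and $\partial+t$ be given by the Koszul formula for $S\otimes1$, $T\otimes1$ and $R$, respectively.
The entries of $S$ doubly commute, so $\partial\partial^*+\partial^*\partial$ is the sum of the four commuting one-variable Laplacians.
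It follows that $\partial$ has closed range, and that the harmonic space of the block $a$ is
\[
\delta_0^{\otimes4}\otimes(H_a\otimes\ell^2)\otimes\bigwedge_{i:\,a_i<0}\mathbf e_i .
\]
It lies in degree $0$ for $y_j$, in degree $1$ for $x_j$ and $w$, and in degree $2$ for $z$.

Every $\Delta_{ba}$ fixes $\delta_0^{\otimes4}$, so $\varphi$ maps the harmonic space into itself.
Hence $\Gamma\varphi P=0$, and
\[
Pt(1+\Gamma t)^{-1}P=P\varphi(1+\Gamma\varphi)^{-1}P+O(\eps)=\varphi P+O(\eps).
\]
The operator on the left has degree one.
It is admissible, because $P$ and $\Gamma$ are block diagonal.
In particular it has no component from $y_j$ to $x_l$ for $l\ne j$.
Denote its components along $y_j\to x_j$, $y_j\to w$, $x_j\to z$ and $w\to z$ by $ca_j'$, $cf_j'$, $-cg_j'$ and $cb'$.
Then $(a_j',f_j',g_j')=(h,f_j,g_j)\otimes1+O(\eps)$, and Lemma \ref{lem:hpl}(1) gives the {\em exact} relations
\[
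b'f_j'=g_j'a_j'\qquad(j=1,\ldots,18).
\]
By Lemma \ref{lem:encode}, the operator $a_1'=h\otimes1+O(\eps)$ intertwines a tuple $(X,0)\otimes1+O(\eps)$ with a tuple $(X,e_0)\otimes1+O(\eps)$.
For small $\eps$ this contradicts Proposition \ref{prop:chain}(2).
\end{proof}

\subsection{Eight matrices}

The blocks used above have nonzero Fredholm index, which prevents us from cutting them down to matrices.
We shall now use six quasidiagonal operators to enforce admissibility, and two matrices to carry the obstruction.
We begin with the latter.

Let $f=f^X$, a system of $17$ maps.
Put $(H_j,h_j)=(H,h)$ for $1\le j\le17$, and $(H_0,h_0)=(H\oplus H,h\oplus h)$.
Let $\cE=\bigoplus_{a=0}^{17}\cE_a$, where $\cE_a=\bC^{N+1}\otimes H_a$.
The centre is $\cE_0$ and the other summands are the arms.
On the basis $\delta_0,\ldots,\delta_N$ of $\bC^{N+1}$, let $J$ be the nilpotent shift $\delta_l\mapsto\delta_{l+1}$, let $\Lambda\delta_l=\frac{4l}N\delta_l$, and let $E_{00}$ be the projection onto $\bC\delta_0$.
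Define
\[
A_0=(J\otimes1)\oplus\bigoplus_{j=1}^{17}(J^*\otimes1),\qquad
A=A_0+\sum_{j=1}^{17}A_j,\qquad
Q=\bigoplus_{a=0}^{17}(\Lambda\otimes1+1\otimes h_a),
\]
where $A_j=E_{00}\otimes f_j$ maps $\cE_j$ to $\cE_0$.
Each of $A_0,\ldots,A_{17}$ commutes with $Q$ up to $O(1/N)$.

\begin{lemma}\label{lem:pair}
For some $\eps>0$ independent of $N$, no commuting pair of admissible operators is within $\eps$ of $(A,Q)\otimes1$.
\end{lemma}

\begin{proof}
Let $(A',Q')$ be such a pair; we suppress the ampliation from the notation.
Write
\[
A'=\begin{pmatrix}\alpha&\beta\\\gamma&\mu\end{pmatrix}\colon\ \ran A_0^*\oplus\ker A_0\longrightarrow\ran A_0\oplus\ker A_0^* .
\]
Then $\alpha$ is within $\eps$ of the unitary induced by $A_0$, the corners $\beta$ and $\gamma$ are $O(\eps)$, and $\mu=\sum_{j\ge1}A_j+O(\eps)$.
Put
\[
\Xi_0=\begin{pmatrix}1&\alpha^{-1}\beta\\0&1\end{pmatrix},\qquad
\Xi_1=\begin{pmatrix}1&0\\-\gamma\alpha^{-1}&1\end{pmatrix},\qquad
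n=\mu-\gamma\alpha^{-1}\beta ,
\]
so that $\Xi_1A'\Xi_0^{-1}=\alpha\oplus n$.
If $q_i$ is the lower right corner of $\Xi_iQ'\Xi_i^{-1}$, then $q_1n=nq_0$.

Both $\ker A_0$ and $\ker A_0^*$ are copies of $\bigoplus_aH_a$.
Up to $O(\eps)$, the operator $q_0$ equals $h_j$ on the arms and $4+h_0$ on the centre, while $q_1$ equals $4+h_j$ on the arms and $h_0$ on the centre.
Let $\pi_0$ be the projection of $\ker A_0$ onto the arms, and $\pi_1$ the projection of $\ker A_0^*$ onto the centre.
The Riesz idempotent $\pi_i'$ of $q_i$ for the circle $|z|=2$ is $\pi_i+O(\eps)$.
Conjugate $q_i$ by $\pi_i\pi_i'+(1-\pi_i)(1-\pi_i')=1+O(\eps)$, and change $n$ accordingly.
Then $q_i$ commutes with $\pi_i$.

All of these operators are admissible, since every inverse involved is a Neumann series around a block diagonal operator.
Hence $\pi_0q_0\pi_0=\bigoplus_ja_j'$ with $a_j'=h+O(\eps)$.
Write $b'=\pi_1q_1\pi_1$ and $\pi_1n\pi_0=(f_1'\ \cdots\ f_{17}')$, so that $f'=f+O(\eps)$.
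The relation $q_1n=nq_0$ gives $b'f_j'=f_j'a_j'$ for all $j$.
By Lemma \ref{lem:encode}, $a_1'$ commutes with $Y(f')=X+O(\eps)$.
For small $\eps$ this contradicts Proposition \ref{prop:chain}(1).
\end{proof}

\begin{theorem}\label{thm:eight}
There are $\eps>0$ and, for every $N$, an $8$-tuple $T$ of contractive matrices with commutators of norm $O(1/N)$, such that no commuting tuple is within $\eps$ of $T\otimes1$.
\end{theorem}

\begin{proof}
Again uniform boundedness suffices.
We first construct an example in infinite dimensions.

\smallskip
{\em Step 1: a quasidiagonal triple.}
Let $M_z$ be the triple of coordinate multipliers on the Hardy space $H^2$ of the unit ball of $\bC^3$, and let $B=M_z\oplus M_z^*$ on $\cB=H^2\oplus H^2$.
The algebra $C^*(M_z)$ is an extension of $C(S^5)$ by the compact operators \cite{Cob}.
Complex conjugation on $S^5$ has degree $-1$, so it acts as $-1$ on $\operatorname{Ext}(S^5)\cong\bZ$, and the extension defined by $B$ is trivial.
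By \cite{BDF}, $B$ is a compact perturbation of a diagonal triple.
In particular, there are finite rank projections $\pi_\nu\uparrow1$ that asymptotically commute with $B$.

The Koszul Laplacian of $M_z$ is the identity modulo compacts, so the Koszul differential has closed range.
The complex is the orthogonal sum of its finite dimensional homogeneous parts.
Its cohomology is therefore that of the polynomial ring, namely the constants in degree $3$.
Passing to adjoints, the cohomology of $M_z^*$ lies in degree $0$.
Consequently the $6$-tuple $\mathbf B=(B\otimes1,1\otimes B)$ on $\cB\otimes\cB$ has a Koszul differential with closed range, and cohomology only in degrees $0$, $3$ and $6$.
Its harmonic space in degree $6$ is spanned by $\Omega=(1,0)\otimes(1,0)$.

\smallskip
{\em Step 2: the tuple.}
For a small constant $\rho>0$, put
\[
(r_j,r_j')=(\rho^j,\rho^{18-j})\quad(1\le j\le17),\qquad(r_0,r_0')=(\rho^{18},\rho^{18}),
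\]
and let $S^a=(r_aB\otimes1,\ 1\otimes r_a'B)$.

We claim that $(S^a\otimes1,S^b\otimes1)$ is rigid for $a\ne b$.
Divide the first three operators $\tau_i$ by $\max\{r_a,r_b\}$ and the last three by $\max\{r_a',r_b'\}$.
This gives an isomorphic complex, with differential $\partial'$ say.
It is within $O(\rho)$ of the Koszul differential $\partial$ of two triples, each of which is, up to sign, left or right multiplication by $B$ on its own tensor factor.
By Step 1, and since $B^*$ is unitarily equivalent to $B$, each of these triples has a map $s_\nu$, made of multiplications on the same side and the same factor, with $\Pi_\nu=0$ in degrees $1$ and $2$.
By \eqref{eq:kunneth}, $\partial s+s\partial=1$ in degrees $1$ and $2$.
For small $\rho$, the operator $\Xi=\partial's+s\partial'$ is invertible in these degrees, and it commutes with $\partial'$.
Thus $s\Xi^{-1}$ proves the claim.

For $0<q<1$, let $D_q$ act on $\cB$ by $(\phi,\psi)\mapsto(\phi(q\,\cdot),0)$.
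It is compact, and $D_qB=qBD_q$.
So $\Delta_j=D_{r_0/r_j}\otimes D_{r_0'/r_j'}$ satisfies $\Delta_jS^j=S^0\Delta_j$ and $\Delta_j\Omega=\Omega$.
On $\cB\otimes\cB\otimes\cE$ put
\begin{equation}\label{eq:T8}
(T_1,\ldots,T_6)=\bigoplus_aS^a\otimes1_{\cE_a},\qquad
T_7=1\otimes A_0+\sum_{j=1}^{17}\Delta_j\otimes A_j,\qquad
T_8=1\otimes Q .
\end{equation}
All commutators vanish except $[T_7,T_8]=O(1/N)$.

\smallskip
{\em Step 3: nearby commuting tuples.}
Suppose that $R$ is commuting and $\|R-T\otimes1\|\le\eps$.
By Remark \ref{rem:split} we may assume, at the cost of an error $O(\eps)$, that $(R_1,\ldots,R_6)=\bigoplus_aR^a$.
Let
\[
\mathbb D_a=\{\lambda\in\bC^6:|\lambda_i|<cr_a\text{ for }i\le3,\ |\lambda_i|<cr_a'\text{ for }i>3\}.
\]
For $\lambda\in\mathbb D_a$, divide the entries of $R^a-\lambda$ by $r_a$ and $r_a'$, respectively.
The result is within $c+O(\eps)$ of $\mathbf B\otimes1$.
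Fix $c$, depending only on $\mathbf B$, so that Lemma \ref{lem:hpl}(2) applies to perturbations of size $2c$.
We may assume that $2\rho<c$, and we take $\eps$ small after $\rho$ has been fixed.
The lemma gives idempotents $\Phi_a(\lambda)$, holomorphic in $\lambda\in\mathbb D_a$, with
\[
\ran\Phi_a(\lambda)=\Omega\otimes\cE_a\otimes\ell^2,\qquad\ker\Phi_a(\lambda)=\sum_{i=1}^6\ran(R_i^a-\lambda_i).
\]
The idempotent $\Phi=\bigoplus_a\Phi_a(0)$ is within $O(\eps)$ of the orthogonal projection onto $\Omega\otimes\cE\otimes\ell^2$, and its kernel is invariant under $R_7$ and $R_8$.
Hence the operators $A'=\Phi R_7|_{\ran\Phi}$ and $Q'=\Phi R_8|_{\ran\Phi}$ commute, and $(A',Q')=(A,Q)\otimes1+O(\eps)$.

We show that $A'$ and $Q'$ are admissible.
Let $b\ne0$ and $a\ne b$, and let $C$ be the block of $R_7$ or $R_8$ from $a$ to $b$, so that $CR^a=R^bC$.
Either $r_a\le\rho r_b$ or $r_a'\le\rho r_b'$; by symmetry, assume the former.
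On the nonempty open subset $\{|\lambda_1|>2r_a\}$ of $\mathbb D_b$ the operator $R_1^a-\lambda_1$ is invertible.
There
\[
\Phi_b(\lambda)C=\Phi_b(\lambda)(R_1^b-\lambda_1)C(R_1^a-\lambda_1)^{-1}=0 .
\]
By the identity theorem, $\Phi_b(0)C=0$.
So $(A',Q')$ is admissible, which contradicts Lemma \ref{lem:pair} when $\eps$ is small.

\smallskip
{\em Step 4: passing to matrices.}
Let $Z$ be the tuple consisting of $B$ and the finitely many operators $D_q$ used above.
The projections $\pi_\nu$ asymptotically commute with $Z$, so the compressions $Z^{(\nu)}$ of $Z$ to $\pi_\nu\cB$ converge strongly to $Z$.
The algebra $C^*(Z)$ is commutative modulo compacts, hence nuclear.
By Remark \ref{rem:log}, there are unitaries $u_\nu$ with $u_\nu(Z^{(\nu)}\otimes1)u_\nu^*\to Z\otimes1$ in norm.

Define matrices $T^{(\nu)}$ by \eqref{eq:T8}, with $Z^{(\nu)}$ in place of $Z$ in both tensor factors.
Conjugating by $u_\nu\otimes u_\nu\otimes1_\cE$, we see that unitary conjugates of $T^{(\nu)}\otimes1$ converge in norm to $T\otimes1$.
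So for large $\nu$ the commutators of $T^{(\nu)}$ are $O(1/N)$, and no commuting tuple is within $\eps/2$ of $T^{(\nu)}\otimes1$.
\end{proof}

\begin{remark}
By Voiculescu's theorem, the conclusions of Theorems \ref{thm:four} and \ref{thm:eight} hold, with any smaller $\eps$, in every faithful representation of $C^*(T)$.
Appending zeros gives examples with any larger number of variables.
Our method stops at four, because separating two arms requires both $\ind(a,b)$ and $\ind(b,a)=d-\ind(a,b)$ to be at least $2$.
The problem remains open for two or three operators, and for two to seven matrices.
\end{remark}

\end{document}
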